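\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}

\begin{document}

\title{On the number of high-dimensional\\ acyclic tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every $d\ge2$ the number of acyclic $d$-dimensional tournaments on $n$ vertices is $((c_d+o(1))n)^{\binom nd}$. Here $c_d=e^{\theta}/(1+d\theta)$, and $\theta\in(0,1)$ solves $(1-\theta)e^{(d+1)\theta}=1+d\theta$. For example, $c_2=0.841\ldots$ This closes the exponential gap between the bounds of Linial and Morgenstern, both of which are improved. We prove that the same formula gives the unweighted number of $d$-dimensional hypertrees, which closes the corresponding gap in the work of Kalai and of Linial and Peled.
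\end{abstract}

\section{Introduction}

An acyclic tournament is the same thing as a linear order, so there are $n!$ of them on $n$ vertices. Linial and Morgenstern~\cite{LM} studied what becomes of this count when one orients the $d$-dimensional faces of a simplex rather than its edges. They determined it up to a factor exponential in $n^d$. Here we determine it up to a factor $e^{o(n^d)}$.

Let us fix the terminology. Throughout, $d\ge2$ is fixed, $n\to\infty$, and logarithms are natural. A {\em face} is a $(d+1)$-subset of $[n]$, and a {\em ridge} is a $d$-subset. We write
\[
k=d+1,\qquad m=\binom nd,\qquad N=\binom n{d+1}.
\]
The coordinates of $\R^m$ are indexed by the ridges. The {\em boundary} $\partial\sigma\in\R^m$ of a face $\sigma=\{i_0<\dots<i_d\}$ has entry $(-1)^{d-j}$ at $\sigma\setminus\{i_j\}$, and zeros elsewhere. A {\em $d$-tournament} gives each face a sign $\epsilon_\sigma$. It is {\em acyclic} if no nontrivial nonnegative combination of the vectors $\epsilon_\sigma\partial\sigma$ vanishes. Let $a_d(n)$ be the number of acyclic $d$-tournaments on $[n]$. The main result of~\cite{LM} is
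\begin{equation}\label{old}
\left((e^{-H_d}-o(1))\,n\right)^{m}\le a_d(n)\le\left(\frac{e}{d+1}\,n\right)^{m},
\qquad H_d=1+\frac12+\dots+\frac1d .
\end{equation}
Pohoata and Zhu~\cite{PZ} later identified these tournaments with the vertices of a zonotope, the acyclohedron. We know of no improvement to the lower bound in~(\ref{old}).

A related enumeration problem is older. A set of faces is a {\em forest} if their boundaries are linearly independent over $\R$. A {\em hypertree} is a forest of the largest possible size, which is $\binom{n-1}d$. Kalai~\cite{Kalai} found an exact formula for the number of hypertrees weighted by their squared torsion, but only bounds for their actual number. The best bounds we know of are due to Linial and Peled~\cite{LP}. For $d=2$ they show that there are at least about $(0.751n)^m$ hypertrees. For every $d\ge 2$ they show that there are at most $((e-\varepsilon_d)n/(d+1))^m$, for some $\varepsilon_d>0$. Their upper bound carries over to $a_d(n)$ by inequalities~(\ref{easy}) and~(\ref{trees}) below.

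In Section~\ref{sec:enum} we state our main result (Theorem~\ref{main}), which gives the exact growth constant for both problems, and reduce it to three propositions. In Section~\ref{sec:chambers} we show that there are nearly as many acyclic tournaments as forests. In Section~\ref{sec:lower} we construct many forests, and in Section~\ref{sec:upper} we prove a matching upper bound. Some questions that remain are collected in Section~\ref{sec:final}.

\subsection{Hyperplane arrangements}

We regard $\partial\sigma$ also as a linear form on $\R^m$. By linear programming duality, $a_d(n)$ is the number of chambers in the arrangement of the $N$ hyperplanes $\partial\sigma=0$; see~\cite[Section 2.1]{LM}.

Consider any finite, linearly ordered family of nonzero linear forms on a real vector space. Proportional forms are allowed. A {\em circuit} is a minimal dependent subfamily. If $I$ is independent and $\sigma\notin I$ lies in its span, then $I\cup\{\sigma\}$ contains a unique circuit $C(\sigma,I)$. We call $I$ an {\em NBC set} (for ``no broken circuit'') if no such $\sigma$ is the first element of $C(\sigma,I)$. The following combines theorems of Whitney and Zaslavsky; see~\cite{Stanley}.

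\begin{fact}\label{nbc}
For every linear order, the number of NBC sets equals the number of chambers of the arrangement defined by the forms.
\end{fact}

Let $Z_j$ be the number of forests with $j$ faces, and put $Z(p)=\sum_jZ_jp^j$. Fact~\ref{nbc} implies that
\begin{equation}\label{easy}
a_d(n)\le Z(1).
\end{equation}

\section{Enumerating acyclic tournaments}\label{sec:enum}

\begin{theorem}\label{main}
Let $d\ge2$, let $\theta$ be the unique root in $(0,1)$ of
\begin{equation}\label{theta}
(1-\theta)e^{(d+1)\theta}=1+d\theta,
\end{equation}
and put $c_d=e^\theta/(1+d\theta)$. Then
\[
a_d(n)=\big((c_d+o(1))\,n\big)^{\binom nd}.
\]
The number of $d$-dimensional hypertrees on $[n]$ is also $((c_d+o(1))n)^{\binom nd}$.
\end{theorem}

The first few constants compare with those in~(\ref{old}) as follows.
\[
\begin{array}{c|ccc}
d& e^{-H_d}& c_d& e/(d+1)\\ \hline
2&0.223&0.841&0.906\\
3&0.160&0.665&0.680\\
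4&0.125&0.540&0.544
\end{array}
\]

The first two propositions below give the lower bound, and the third gives the upper bound.

\begin{prop}\label{propA}
Fix $\lambda\ge1$ and let $p=\lambda/n$. Then
\[
a_d(n)\ge e^{-O(n)}\,Z(p)\,p^{-m}\left(1+\sqrt{2ed/\lambda}\right)^{-2m}.
\]
\end{prop}

\begin{prop}\label{propB}
For every fixed $\lambda\ge1$ we have $Z(\lambda/n)\ge(\lambda c_d-o(1))^m$.
\end{prop}

\begin{prop}\label{propC}
$Z(1)\le O(m)\,\big(c_d(n+1)\big)^m$.
\end{prop}

We first deduce the theorem from them.

\begin{proof}[Proof of Theorem~\ref{main}]
Since $d\ge2$, we have $n=o(m)$. Propositions~\ref{propA} and~\ref{propB} therefore give
\[
\liminf_{n\to\infty}\frac{a_d(n)^{1/m}}n\ge c_d\left(1+\sqrt{2ed/\lambda}\right)^{-2}
\]
for every $\lambda\ge1$. Let $\lambda\to\infty$. Together with~(\ref{easy}) and Proposition~\ref{propC}, this shows that both $a_d(n)$ and $Z(1)$ are $((c_d+o(1))n)^m$.

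The number of hypertrees is $Z_r$, where $r=\binom{n-1}d$. By~\cite[Claim 3.1]{LP}, a forest with $j$ faces can be extended by one face in at least $N(1-j/r)$ ways. Thus $(j+1)Z_{j+1}\ge N(1-j/r)Z_j$, and so $Z_j\le\binom rj(r/N)^{r-j}Z_r$. As $r/N=k/n$,
\begin{equation}\label{trees}
Z_r\le Z(1)\le(1+k/n)^rZ_r=e^{o(m)}Z_r .
\end{equation}
The second assertion follows.
\end{proof}

\subsection{The constant}

Put $z=k\theta$. Equation~(\ref{theta}) is equivalent to
\begin{equation}\label{z}
z+\frac{z^2}{e^z-1-z}=k.
\end{equation}
The left-hand side is the mean of the conditioned Poisson distribution
\begin{equation}\label{pi}
\pi_j=\frac{z^j}{j!\,(e^z-1-z)}\qquad(j\ge2).
\end{equation}
This mean increases strictly from $2$ to $\infty$ with $z$, so $\theta$ exists and is unique. (The number $e^{-z}$ is the constant $t_d^*$ of~\cite{LP}.) At $z=2.1$ the mean is $2.97\ldots<k$, so the root satisfies $z>2.1$. The fraction in~(\ref{z}) decreases with $z$, and hence $k-z<1$. In particular,
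\begin{equation}\label{sub}
\theta>\frac d{d+1}\quad\text{and}\quad d(1-\theta)<1 .
\end{equation}

Let $h(x)=-x\log x-(1-x)\log(1-x)$, and define
\[
\gamma=\Big(\frac ke\Big)^d\,\frac{e^z-1-z}{z^k},\qquad
\phi(x)=h(x)+dx\log x+x\log\gamma .
\]
The function $\phi$ will appear in both bounds, where it counts structures whose core occupies a fraction $x$ of the ridges.

\begin{lem}\label{const}
We have $\phi(\theta)=\log c_d$. Moreover, there is an $\alpha\in(0,1)$ such that $\phi\le\log c_d$ on $[\alpha,1]$ and
\begin{equation}\label{alpha}
h(\alpha)+d\alpha\log\alpha<(1-\alpha)\log c_d .
\end{equation}
\end{lem}

\begin{proof}
By~(\ref{z}), $\gamma=e^{-d}/(\theta^{d-1}(1-\theta))$. Substituting and using~(\ref{theta}), we get $\phi(\theta)=-d\theta-\log(1-\theta)=\log c_d$.

For $d\ge3$ take $\alpha=1/2$. Then~(\ref{alpha}) reads $c_d>2^{2-d}$, which holds because $c_d>e^{3/4}/(d+1)>2/(d+1)$. For $d=2$ take $\alpha=1/5$. Then~(\ref{alpha}) reads $c_2>5^{3/4}/4=0.835\ldots$ Since $\theta>0.7$ and $e^x/(1+2x)$ increases for $x>1/2$, we have $c_2>e^{0.7}/2.4=0.839\ldots$

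Finally,
\[
\phi'(x)=\log\frac{x^{d-1}(1-x)}{\theta^{d-1}(1-\theta)} .
\]
The numerator is unimodal with its peak at $(d-1)/d<\theta$. So $\phi$ first decreases, then increases until $\theta$, and then decreases. Its maximum on $[\alpha,1]$ is thus attained at $\alpha$ or at $\theta$. Also $\log\gamma=\phi(1)\le\log c_d$, and with~(\ref{alpha}) this gives $\phi(\alpha)<\log c_d$.
\end{proof}

\section{From forests to chambers}\label{sec:chambers}

We prove Proposition~\ref{propA} in two steps. We show that a typical forest is not too unlikely to be an NBC set in a random order, because its circuits are long. We then show that every NBC set has many NBC extensions.

Let $Y(p)$ be the random set that contains each face independently with probability $p$. A {\em core} is a nonempty set of faces in which no ridge lies in exactly one face. We use the following theorem of Aronshtam, Linial, {\L}uczak and Meshulam~\cite[Theorem 4.1]{ALLM}.

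\begin{fact}\label{cores}
For every $c>0$ there is a $\delta>0$ such that, with probability $1-o(1)$, every minimal core in $Y(c/n)$ with at most $\delta n^d$ faces contains the boundary of a $(d+1)$-simplex.
\end{fact}

Every circuit of faces is a core, and so contains a minimal core. On the event in Fact~\ref{cores}, every circuit in $Y(c/n)$ of size at most $\delta n^d$ is therefore itself the boundary of a $(d+1)$-simplex.

\begin{lem}\label{order}
Fix $\lambda\ge1$ and let $p=\lambda/n$. There is a linear order on the faces such that $\sum_{I\ \mathrm{NBC}}p^{|I|}\ge e^{-O(n)}Z(p)$.
\end{lem}

\begin{proof}
Choose a forest $I$ with probability $p^{|I|}/Z(p)$. Given the status of all other faces, a face belongs to $I$ with probability at most $p$. Hence we can couple $I$ with $Y=Y(p)$ so that $I\subseteq Y$.

Take $\delta$ from Fact~\ref{cores} with $c=\lambda+1$. Let $D_1$ be the set of faces $\sigma$ such that $Y\cup\{\sigma\}$ contains the boundary of a $(d+1)$-simplex through $\sigma$. Let $D_2$ be the set of faces $\sigma$ such that $Y\cup\{\sigma\}$ contains a circuit through $\sigma$ of size at most $\delta n^d$ that is not such a boundary.

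We have $\E|D_1|\le Nnp^{d+1}=O(n)$. If $|D_2|\ge n$, then an independent copy of $Y(1/n)$ meets $D_2$ with probability at least $1-1/e$. The union of this copy with $Y$ is dominated by $Y(c/n)$, so Fact~\ref{cores} yields $\Pr(|D_2|\ge n)=o(1)$. Consequently, with probability at least $1/2$,
\begin{equation}\label{long}
\sum_\sigma\frac1{|C(\sigma,I)|}\le|D_1|+|D_2|+\frac N{\delta n^d}=O(n),
\end{equation}
where the sum is over the faces $\sigma\notin I$ in the span of $I$.

Fix a forest $I$ satisfying~(\ref{long}), and order the faces by independent uniform labels in $[0,1]$. The event that $\sigma$ is not first in $C(\sigma,I)$ has probability $1-1/|C(\sigma,I)|$. Each of these events is decreasing in the labels of $I$ and increasing in the other labels. By Harris's correlation inequality~\cite{Harris}, $I$ is an NBC set with probability at least
\[
\prod_\sigma\left(1-\frac1{|C(\sigma,I)|}\right)=e^{-O(n)} .
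\]
So the asserted inequality holds on average over the order.
\end{proof}

The next lemma adapts the vertex-by-vertex construction of~\cite{LM} to an arbitrary subspace.

\begin{lem}\label{subspace}
Let $U\subseteq\R^m$ be a subspace of dimension $u\ge1$. The forms $\partial\sigma$ that do not vanish identically on $U$ cut it into at least $\big(u/(e\binom n{d-1})\big)^u$ chambers.
\end{lem}

\begin{proof}
Put the ridge $\tau$ in the {\em block} $\rho=\tau\setminus\{\max\tau\}$. List the ridges block by block, in nonincreasing order of the sum of the elements of $\rho$. Two ridges in the same block span a face, and all the other ridges of that face lie in earlier blocks.

Call a coordinate a {\em pivot} if its restriction to $U$ is not a linear combination of the earlier coordinates. The pivots $y_1,\dots,y_u$ form a coordinate system on $U$. Suppose that $y_i$ is preceded by $\nu_i$ pivots $y_l$ in its own block. Each of them gives a hyperplane of the form $y_i=\pm y_l+g_{il}$, where $g_{il}$ depends only on pivots in earlier blocks. The right-hand sides are $\nu_i$ distinct linear functions of $y_1,\dots,y_{i-1}$, so they take distinct values at a generic point.

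Add these hyperplanes for $i=1,\dots,u$ in turn. At step $i$, every chamber in the variables $y_1,\dots,y_{i-1}$ gives rise to at least $\nu_i+1$ chambers in $y_1,\dots,y_i$. If the block $\rho$ has $u_\rho$ pivots, we obtain at least $\prod_\rho u_\rho!\ge\prod_\rho(u_\rho/e)^{u_\rho}$ chambers. There are at most $\binom n{d-1}$ blocks, and the convexity of $x\log x$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propA}]
Use the order from Lemma~\ref{order}, and let $W_j$ be the number of NBC sets of size $j$. Let $I$ be an NBC set of size $m-u$, and let $U$ be the $u$-dimensional subspace on which its forms vanish. Restrict to $U$ the forms outside the span of $I$, keeping their order, and let $J$ be an NBC set of this restricted family.

We claim that $I\cup J$ is an NBC set of the original family. It is clearly independent. Let $\sigma\notin I\cup J$ lie in its span. If $\sigma$ is in the span of $I$, then $C(\sigma,I\cup J)=C(\sigma,I)$. Otherwise $C(\sigma,I\cup J)$ contains the circuit $C(\sigma,J)$ of the restricted family. In neither case is $\sigma$ first, which proves the claim.

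For large $n$ we have $\binom n{d-1}\le2dm/n$, and always $(m/u)^u\le\binom mu$. By Fact~\ref{nbc} and Lemma~\ref{subspace} there are therefore at least $(n/(2ed))^u/\binom mu$ choices of $J$. On the other hand, an NBC set has at most $\binom mu$ subsets of size $m-u$. Hence
\[
W_{m-u}\le a_d(n)\binom mu^2\Big(\frac{2ed}n\Big)^u .
\]
Summing over $u$, we get
\[
\sum_jW_jp^j\le a_d(n)\,p^m\sum_u\binom mu^2\Big(\frac{2ed}\lambda\Big)^u
\le a_d(n)\,p^m\left(1+\sqrt{2ed/\lambda}\right)^{2m}.
\]
Lemma~\ref{order} completes the proof.
\end{proof}

\section{Constructing many forests}\label{sec:lower}

For a multiset $X$ of faces, let $\beta(X)$ be $|X|$ minus the rank of the boundaries of its members. We write $\Ent$ for Shannon entropy. It suffices to find a random $X$ with small $\beta$ and large entropy.

\begin{prop}\label{random}
For every $\varepsilon>0$ and all large $n$ there is a random multiset $X$ of faces, taking finitely many values, such that
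\[
\E|X|\ge(1-\varepsilon)m,\qquad \E\beta(X)\le\varepsilon m,\qquad
\Ent(X)\ge\E|X|\log n+m(\log c_d-\varepsilon).
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{propB}]
Let $p=\lambda/n$ and $0<\varepsilon<1$. Every multiset $X'$ consists of a forest and $\beta(X')$ further faces. Therefore
\[
\sum_{X'}p^{|X'|}\varepsilon^{\beta(X')}\le Z(p)(1-\varepsilon p)^{-N}\le Z(p)e^{\varepsilon\lambda m}.
\]
By Jensen's inequality, the logarithm of the left-hand side is at least $\Ent(X)+\E|X|\log p+\E\beta(X)\log\varepsilon$, with $X$ as in Proposition~\ref{random}. Thus, for large $n$,
\[
\frac1m\log Z(p)\ge(1-\varepsilon)\log\lambda+\log c_d-\varepsilon+\varepsilon\log\varepsilon-\varepsilon\lambda .
\]
Now let $\varepsilon\to0$.
\end{proof}

The multiset $X$ will have two parts. On a fraction $\theta$ of the ridges we place a random complex whose degrees follow~(\ref{pi}). Each remaining ridge chooses one face that contains it, as in the $1$-out model of Linial and Peled~\cite{LP}. The distribution~(\ref{pi}) is familiar from the $2$-cores that govern the threshold for random XORSAT~\cite{DM,PS}. We need two preliminary lemmas.

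\subsection{Random greedy matchings}

Let $\G$ be a $k$-uniform hypergraph on $M$ vertices. Assume that all degrees are $(1+o(1))\Delta$, where $\Delta\to\infty$, and that every two vertices lie in $O(1)$ common edges. Give the edges independent Poisson clocks of rate $1/\Delta$. When a clock rings, add its edge to the current matching if it is disjoint from that matching. Let $\M_t$ be the matching at time $t$, and put
\[
s(t)=(1+dt)^{-1/d},\qquad\text{so that } s'=-s^k .
\]
This process was analyzed by Spencer~\cite{Spencer} and by R\"odl and Thoma~\cite{RT}. We include a proof of the form of their result that we need.

\begin{lem}\label{greedy}
Fix $t_*>0$ and integers $j,a\ge0$.
\begin{enumerate}
\item[(i)] Uniformly over $t\le t_*$, matchings $F$ with $j$ edges, and sets $A$ of $a$ vertices not covered by $F$,
\[
\Delta^j\Pr(F\subseteq\M_t\text{ and $\M_t$ covers no vertex of }A)=(1-s(t))^js(t)^a+o(1).
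\]
\item[(ii)] $\Ent(\M_{t_*})\ge\E|\M_{t_*}|\,(\log\Delta+1)-(1+o(1))M$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Denote the left-hand side by $Q_{F,A}(t)$. It is at most $t^j$, since the clocks of $F$ must ring. The forward equation of the process is
\[
Q'_{F,A}=\sum_{f\in F}Q_{F\setminus\{f\},\,A\cup f}-\frac1\Delta\sum_fQ_{F,\,A\cup f},
\]
where the second sum is over the edges that meet $A$ and are disjoint from the edges of $F$. There are $(a+o(1))\Delta$ such edges, and all but $O(1)$ of them have $|A\cup f|=a+d$. The functions $y_{j,a}=(1-s)^js^a$ have the same initial values as $Q_{F,A}$, and satisfy
\[
y_{j,a}'=jy_{j-1,a+k}-ay_{j,a+d}.
\]
Let $\varepsilon_{j,a}(t)$ be the limit superior, as $\Delta\to\infty$, of the largest value of $|Q_{F,A}-y_{j,a}|$ on $[0,t]$ over all $F$ and $A$. Then $\varepsilon_{j,a}(t)\le1+t^j$, and by the reverse Fatou lemma,
\[
\varepsilon_{j,a}(t)\le\int_0^t\big(j\,\varepsilon_{j-1,a+k}+a\,\varepsilon_{j,a+d}\big).
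\]
We show by induction on $j$ that all the $\varepsilon_{j,a}$ vanish, so the first term of the integrand may be dropped. Suppose that $\varepsilon_{j,a}(t_0)=0$ for every $a$, as is the case for $t_0=0$. Iterating the inequality $i$ times gives, for $t>t_0$,
\[
\varepsilon_{j,a}(t)\le(1+t^j)\,\frac{a(a+d)\cdots(a+(i-1)d)}{i!}\,(t-t_0)^i .
\]
This tends to $0$ with $i$ if $t-t_0<1/d$. We may thus advance in steps of length $1/(2d)$ to any given time.

(ii) Write $\M=\M_{t_*}$, and let $t_f$ be the time at which $f\in\M$ was added. Let $V_t$ be the number of edges disjoint from $\M_t$. The pair $(\M,(t_f)_{f\in\M})$ has density
\[
\varrho=\Delta^{-|\M|}\exp\Big(-\frac1\Delta\int_0^{t_*}V_t\,dt\Big).
\]
Edges are added at rate $V_t/\Delta$, so $-\E\log\varrho=\E|\M|(\log\Delta+1)$.

Let $P$ be the probability mass function of $\M$. Since $\int_0^{t_*}s^k\le1$, the density $\varrho'=P(\M)\prod_{f\in\M}s(t_f)^k$ has total mass at most $1$. Jensen's inequality gives $\E\log(\varrho'/\varrho)\le0$, that is,
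\[
\Ent(\M)\ge-\E\log\varrho+k\,\E\sum_{f\in\M}\log s(t_f).
\]
By (i), $\E V_t=(s(t)^k+o(1))M\Delta/k$. The last term is therefore
\[
(1+o(1))M\int_0^{t_*}s^k\log s\,dt=(1+o(1))M\int_{s(t_*)}^1\log x\,dx\ge-(1+o(1))M.\qedhere
\]
\end{proof}

\subsection{A recursion on trees}

We consider ordered rooted trees in which each node has a finite number of {\em branches}, and each branch leads to $d$ children. Given such a tree and an integer $R\ge1$, assign the value $\xi=1$ to the nodes at depth $R$. To a node of smaller depth assign
\begin{equation}\label{rec}
\xi=\Big(1+\sum_iY_i^{-1}\Big)^{-1},
\end{equation}
where $Y_i$ is the sum of the values of the $d$ children on its $i$-th branch.

For a distribution $\nu$ on $\{2,3,\dots\}$ with finite mean, let $\hat\nu_j=j\nu_j/\sum_ii\nu_i$. In the {\em $\nu$-tree}, the root has $B\sim\nu$ branches and every other node has $\hat B-1$ branches, with $\hat B\sim\hat\nu$, all independently. Let $\xi_R(\nu)$ be the value of its root.

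The recursion~(\ref{rec}), and the symmetry argument in the next proof, come from the work of Bordenave, Lelarge and Salez~\cite{BLS} on the rank of sparse random graphs. They were brought to simplicial complexes by Linial and Peled~\cite{LP0,LP}.

\begin{lem}\label{tree}
For the distribution $\pi$ in~(\ref{pi}), $\E\xi_R(\pi)\to0$ as $R\to\infty$.
\end{lem}

\begin{proof}
The value of each node decreases with $R$, and the limits satisfy~(\ref{rec}) with the convention $1/0=\infty$. Let $\xi^*$ be the limit at the root. Let $\xi_0,\dots,\xi_d$ be independent copies of the limit at a non-root node, and let $q=\Pr(\xi_0=0)$. We have $\xi^*>0$ exactly when all the $Y_i$ at the root are positive. So $\Pr(\xi^*>0)=G(1-q^d)$, where
\[
G(x)=\sum_j\pi_jx^j=\frac{e^{zx}-1-zx}{e^z-1-z}.
\]
On this event, $1-\xi^*=\sum_iY_i^{-1}/(1+\sum_lY_l^{-1})$. Singling out the $i$-th branch size-biases $B$, whose mean is $k$, and the other $\hat B-1$ branches produce a copy of $\xi_0$. Hence, with $Y=\xi_1+\dots+\xi_d$,
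\[
\E[1-\xi^*;\ \xi^*>0]=k\,\E\Big[\frac{\xi_0}{\xi_0+Y};\ \xi_0>0,\ Y>0\Big].
\]
By symmetry, the right-hand side is the probability that at least two of $\xi_0,\dots,\xi_d$ are positive, which is $1-kq^d+dq^k$. Thus $\E\xi^*=\Phi(q)$, where
\[
\Phi(x)=G(1-x^d)-1+kx^d-dx^k .
\]

It remains to show that $\Phi\le0$ on $[0,1]$. We have $\Phi(0)=\Phi(1)=0$. By~(\ref{z}), $G'(x)=k(e^{zx}-1)/(e^z-1)$, and so
\[
\Phi'(x)=kdx^{d-1}(\chi(x)-x),\qquad\text{where }\chi(x)=\frac{1-e^{-zx^d}}{1-e^{-z}} .
\]
On $(0,1)$ the function $\chi''$ is a positive multiple of $d-1-dzx^d$, so it has at most one zero there. By Rolle's theorem $\chi(x)-x$ has at most three zeros in $[0,1]$, and two of them are $0$ and $1$. Also $\chi(x)<x$ for small $x>0$, because $d\ge2$. So $\Phi$ first decreases and changes direction at most once, and the claim follows.
\end{proof}

\subsection{Proof of Proposition~\ref{random}}

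\paragraph{Parameters.}
Let $\eta>0$ be small. Let $\pi^L$ be $\pi$ conditioned on $j\le L$, and let $\kappa\le k$ be its mean. For a time $t_*$, write $s=s(t_*)$ and
\[
\Psi=h(\theta)+\theta\sum_j\pi^L_j\log\frac1{j!\,\pi_j^L}
+(1-s)\frac{\theta\kappa}k\big(1+d\log(\theta\kappa)\big)-\theta\kappa .
\]
As $L,t_*\to\infty$, we have $\kappa\to k$ and $s\to0$, and the sum tends to $\log((e^z-1-z)/z^k)$. Hence $\Psi\to\phi(\theta)=\log c_d$.

Using~(\ref{sub}) and Lemma~\ref{tree}, choose first $R$, then $L$, and then $t_*$, so that
\begin{gather*}
(d(1-\theta))^R\le\eta,\qquad \E\xi_R(\pi^L)\le\eta,\qquad \kappa\ge(1-\eta)k,\\
(1-s)^{j_*}\ge1-\eta,\qquad \Psi\ge\log c_d-\eta .
\end{gather*}
Here $j_*$ is the largest possible number of branches in the $\pi^L$-tree cut at depth $R$. The second condition can be met because, for fixed $R$, the law of this cut tree converges in total variation as $L\to\infty$. All these parameters stay fixed as $n\to\infty$.

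\paragraph{The construction.}
Give the ridges independent {\em capacities} $b(\tau)$. With probability $1-\theta$ the capacity is $0$, and otherwise it is drawn from $\pi^L$. Let $S$ be the set of ridges of positive capacity. Place $b(\tau)$ {\em stubs} on each ridge $\tau$. Let $\G$ be the $k$-uniform hypergraph on the stubs in which an edge consists of one stub from each ridge of some face. Two stubs lie in at most $L^{d-1}$ common edges.

For a ridge $\tau$ and a vertex $v\notin\tau$, list the other $d$ ridges of $\tau\cup\{v\}$ in the order of the omitted element of $\tau$. For a fixed $\tau$, different vertices $v$ give disjoint lists. We call $b$ {\em typical} if the following hold up to factors of $1\pm n^{-1/4}$.
\begin{itemize}
\item The number of stubs is $\theta\kappa m$.
\item For every $\tau$ and all $j_1,\dots,j_d\in\{2,\dots,L\}$, the number of vertices $v$ whose list has capacities $j_1,\dots,j_d$ is $n\prod_i\theta\pi^L_{j_i}$.
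\end{itemize}
By Chernoff's bound, $b$ is typical with probability $1-o(1)$. Put $\Delta=n(\theta\kappa)^d$. For typical $b$, every stub lies in
\begin{equation}\label{edges}
(1+o(1))\,\Delta\prod_{i=1}^d\hat\pi^L_{j_i}
\end{equation}
edges whose other ridges have capacities $j_1,\dots,j_d$. In particular, Lemma~\ref{greedy} applies to $\G$, uniformly over typical $b$.

If $b$ is typical, let $\M$ be the greedy matching in $\G$ at time $t_*$. Otherwise let $\M=\emptyset$. Let $K$ be the multiset of faces underlying the edges of $\M$. Independently of all this, let every ridge $\tau$ choose a uniformly random face $\omega(\tau)\supset\tau$. Let $\omega_0$ be the restriction of $\omega$ to the ridges outside $S$. Define the multiset
\[
X=K+\{\omega(\tau):\tau\notin S\}.
\]
Then $|X|\le2m$. By Lemma~\ref{greedy}(i), $\E|K|=(1-s+o(1))\theta\kappa m/k$, and so
\begin{equation}\label{size}
\E|X|\ge(1-2\eta-o(1))m .
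\end{equation}
The {\em deficiency} of $\tau$ is $b(\tau)-\deg_K(\tau)\ge0$. The expected sum of all deficiencies is at most $(k\eta+o(1))m$.

\paragraph{Peeling.}
For distinct ridges $\tau,\tau'\notin S$, draw an arrow from $\tau$ to $\tau'$ if $\tau'\subset\omega(\tau)$. A ridge outside $S$ is {\em long} if it starts a directed walk of length $R$, and {\em short} otherwise. There is no directed cycle of short ridges.

To bound the number of long ridges, start at $\tau$, reveal $\omega(\tau)$, then reveal $\omega$ at the other $d$ ridges of $\omega(\tau)$, and so on for $R$ generations. With probability $1-O(1/n)$, each choice uses a vertex not seen before. In that case all the ridges found are distinct. As $b$ is independent of $\omega$, the ridge $\tau$ is long with probability at most $d^R(1-\theta)^R+o(1)\le\eta+o(1)$.

Remove from $X$ one copy of $\omega(\tau)$ for each long $\tau$. Then repeat the following step while possible: find a ridge that is not long, has deficiency $0$, and lies in exactly one remaining member, and delete that member.

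We claim that at all times the remaining multiset is $K+\{\omega(\tau):\tau\in W\}$ for some set $W$ of short ridges, and that short ridges outside $W$ lie in no remaining member. Indeed, a ridge of $S$ with deficiency $0$ lies in at least two members of $K$. So the ridge $\tau$ used in a step belongs to $W$, and the member deleted is $\omega(\tau)$. This preserves the claim. Moreover, if $W\ne\emptyset$, then some $\tau\in W$ receives no arrow from $W$. This ridge lies only in $\omega(\tau)$, so another step is possible.

The procedure therefore ends with $K$, and on the way it reveals $\omega(\tau)$ for every short $\tau$. Each step lowers both the size and the rank by one, whence
\begin{equation}\label{peel}
\E\beta(X)\le\E\beta(K)+(\eta+o(1))m .
\end{equation}

\paragraph{Entropy.}
Given $b$, at most $\prod_\tau b(\tau)!$ matchings yield the same $K$. The chain rule and Lemma~\ref{greedy}(ii) give
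\begin{align*}
\Ent(b,K,\omega_0)&\ge\Ent(b)+\Ent(\M\mid b)-\sum_\tau\E\log(b(\tau)!)+(1-\theta)m\log(n-d)\\
&\ge\E|X|\log n+m\Psi-o(m).
\end{align*}
By the peeling procedure, $(b,K,\omega_0)$ can be recovered from $X$ and two further vectors. The first lists the $m$ deficiencies. The second is a $0/1$ vector indexed by the pairs consisting of a member of $X$ and one of its ridges, padded to length $2km$. It marks the pair $(\omega(\tau),\tau)$ for each long $\tau$.

A random vector of $\ell$ nonnegative integers with expected sum at most $x\ell$ has entropy at most $\ell\bar h(x)$, where $\bar h(x)=(1+x)\log(1+x)-x\log x$. Therefore
\begin{equation}\label{entropy}
\Ent(X)\ge\E|X|\log n+m\big(\log c_d-\eta-\bar h(k\eta)-2k\bar h(\eta)-o(1)\big).
\end{equation}

\paragraph{Rank.}
Let $U$ be the space of vectors $y\in\R^S$ that are orthogonal to $\partial\sigma$ for all $\sigma\in K$. Let $\Pi$ be the orthogonal projection of $\R^S$ onto $U$. Since $\beta(K)=|K|-|S|+\dim U$ and $\E|K|\le\theta m=\E|S|$, we have
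\begin{equation}\label{trace}
\E\beta(K)\le\E\dim U=\E\sum_{\tau\in S}\Pi_{\tau\tau}.
\end{equation}

Fix a typical $b$ and a ridge $\tau\in S$. Let $\mathcal T$ be a possible outcome of the $\pi^L$-tree cut at depth $R$, with $b(\tau)$ branches at the root and $j$ branches in all. Let $P(\mathcal T)$ be its probability conditioned on $B=b(\tau)$, and let $\xi(\mathcal T)$ be the value of its root.

A {\em copy} of $\mathcal T$ at $\tau$ is built as follows. Place the root at $\tau$, and process the nodes of depth less than $R$ in breadth-first order. At a node placed at $\tau'$, go through the unused stubs of $\tau'$ in order. For each of them pick an edge of $\G$ through it whose face is $\tau'\cup\{v\}$, with $v$ a vertex not seen before. Place the $d$ children on this branch at the other ridges of that face, in their listed order. We require the capacity of each child of depth less than $R$ to be one more than its number of branches in $\mathcal T$.

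The condition on $v$ excludes only $O(1)$ edges at each step. It ensures that the nodes occupy distinct ridges, so a copy is a matching with $j$ edges. By~(\ref{edges}) there are $(1+o(1))\Delta^jP(\mathcal T)$ copies. Since a stub lies in at most one edge of $\M$, the matching $\M$ contains at most one copy at $\tau$, counting all trees $\mathcal T$ together. By Lemma~\ref{greedy}(i), $\M$ thus contains a copy of $\mathcal T$ at $\tau$ with probability at least $(1-\eta)P(\mathcal T)-o(1)$.

We claim that in this case $\Pi_{\tau\tau}\le\xi(\mathcal T)$. Let $y\in U$. For a node $w$ of the copy, let $E_w$ be the sum of the squared entries of $y$ at $w$ and its descendants. We prove $y_w^2\le\xi_wE_w$ by induction from depth $R$, where it is an equality. If $w_1,\dots,w_d$ are the children on a branch of $w$, then $y_w=\sum_i\pm y_{w_i}$. By induction and Cauchy--Schwarz,
\[
y_w^2\le\Big(\sum_i\xi_{w_i}\Big)\Big(\sum_iE_{w_i}\Big).
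\]
Divide by the first factor, sum over the branches, and add $y_w^2$ to both sides. By~(\ref{rec}), this gives $y_w^2/\xi_w\le E_w$. In particular $y_\tau^2\le\xi(\mathcal T)\|y\|^2$. Taking $y$ to be the $\tau$-th column of $\Pi$, for which $y_\tau=\|y\|^2=\Pi_{\tau\tau}$, proves the claim.

As $\Pi_{\tau\tau}\le1$ always, it follows that
\[
\E[\Pi_{\tau\tau}\mid b]\le\sum_{\mathcal T}P(\mathcal T)\,\xi(\mathcal T)+\eta+o(1).
\]
We sum over $\tau\in S$ and average over $b$; atypical $b$ contribute $o(m)$. By~(\ref{trace}),
\[
\E\beta(K)\le\big(\E\xi_R(\pi^L)+\eta+o(1)\big)m\le(2\eta+o(1))m .
\]
So $\E\beta(X)\le(3\eta+o(1))m$ by~(\ref{peel}). Together with~(\ref{size}) and~(\ref{entropy}), this proves Proposition~\ref{random} when $\eta$ is small enough. \qed

\section{An upper bound using log-concavity}\label{sec:upper}

For the upper bound we discard the simplicial structure and keep only the fact that a face has $k$ ridges. A set or sequence of tuples in $[m]^k$ is {\em matchable} if one can pick an entry from each tuple so that the picked symbols are distinct. Let $P_j$ be the probability that $j$ independent uniform tuples from $[m]^k$ are matchable.

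We use the following theorem of Anari, Oveis Gharan and Vinzant~\cite{AOV}; see also~\cite{BH}.

\begin{fact}\label{logconcave}
For every matroid, the polynomial $\sum_I\prod_{x\in I}w_x$, summed over the bases $I$, is log-concave on the positive orthant.
\end{fact}

We combine it with an averaging over symmetries. For this use of log-concavity in transitive matroids, compare Kova\v{c}evi\'c~\cite{Kov}.

\begin{lem}\label{symm}
$Z(1)\le O(1)\,P_m\,(N+m)^m/m!$.
\end{lem}

\begin{proof}
Let $\Omega\subset[m]^k$ consist of the tuples with distinct entries. The matchable subsets of $\Omega$ are the independent sets of a transversal matroid. For $j\le m$, let $g_j$ be the basis polynomial of its truncation to rank $j$.

Identify the ridges with $[m]$, and each face with one tuple that lists its ridges. Let $w\in\R^\Omega$ be the indicator vector of these $N$ tuples. The boundary matrix of a forest has a nonzero maximal minor, so every forest is matchable. Hence $Z_j\le g_j(w)$.

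The symmetric group on $[m]$ preserves $g_j$ and acts transitively on $\Omega$. The average of the images of $w$ is thus the constant vector with entries $N/|\Omega|$. Fact~\ref{logconcave} extends to the closed orthant by continuity, and gives
\[
Z_j\le g_j(w)\le\Big(\frac N{|\Omega|}\Big)^jg_j(1,\dots,1)
\le\Big(\frac{m^k}{|\Omega|}\Big)^j\frac{N^jP_j}{j!}=O(1)\frac{N^jP_j}{j!}.
\]
The last estimate is uniform in $j\le m$, since $m^k/|\Omega|=1+O(1/m)$.

A matchable sequence of length $i$ stays matchable if the next tuple starts with one of the $m-i$ unpicked symbols. So $P_m\ge P_j\,(m-j)!/m^{m-j}$, and
\[
Z(1)\le O(1)\,P_m\sum_{j=0}^m\frac{N^jm^{m-j}}{j!\,(m-j)!}=O(1)\,P_m\frac{(N+m)^m}{m!}.\qedhere
\]
\end{proof}

Let $A_i$ be the number of matchable sequences of $i$ tuples from $[i]^k$, and put
\[
\mu_i=\frac{A_i}{i!\,k^i\,i^{di}} .
\]
In the next lemma $m$ is an arbitrary positive integer.

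\begin{lem}\label{square}
$\mu_m=O(m\,c_d^m)$.
\end{lem}

\begin{proof}
Take $\alpha$ from Lemma~\ref{const}, and let $i_0=\lceil\alpha m\rceil$. In a matchable sequence of $m$ tuples from $[m]^k$, every symbol is picked. If a symbol occurs exactly once, delete it together with its tuple. What remains is matchable, and again has equally many tuples and symbols. Repeat this until either $i_0$ tuples remain, or $i>i_0$ tuples remain and each remaining symbol occurs at least twice.

The number of sequences of $i$ tuples from $[i]^k$ in which every symbol occurs at least twice is
\[
\ell_i=(ki)!\,[x^{ki}](e^x-1-x)^i\le(ki)!\Big(\frac{e^z-1-z}{z^k}\Big)^i=O(\gamma^i)\;i!\,k^i\,i^{di},
\]
where the last step is Stirling's formula.

Suppose that the process stops with $i$ tuples. The surviving positions and symbols can be chosen in $\binom mi^2$ ways. The deleted symbols can be paired with the deleted positions in $(m-i)!$ ways. A deleted tuple contains its own symbol, so it has at most $km^d$ possible values. Therefore
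\[
A_m\le\binom m{i_0}^2(m-i_0)!\,(km^d)^{m-i_0}A_{i_0}
+\sum_{i>i_0}\binom mi^2(m-i)!\,(km^d)^{m-i}\ell_i .
\]
Dividing by $m!\,k^mm^{dm}$ gives
\[
\mu_m\le\binom m{i_0}\Big(\frac{i_0}m\Big)^{di_0}\mu_{i_0}
+O(1)\sum_{i>i_0}\binom mi\Big(\frac im\Big)^{di}\gamma^i .
\]
By Lemma~\ref{const}, each term of the sum is at most $e^{m\phi(i/m)}\le c_d^m$. By~(\ref{alpha}), the coefficient of $\mu_{i_0}$ is $o(c_d^{m-i_0})$. Thus $v_m=\mu_m/c_d^m$ satisfies $v_m\le\frac12v_{\lceil\alpha m\rceil}+O(m)$ for large $m$, and $v_m=O(m)$ follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propC}]
We have $P_m=A_m/m^{km}=\mu_m\,m!\,(k/m)^m$ and $N+m=m(n+1)/k$. Lemma~\ref{symm} therefore reads $Z(1)\le O(1)\,\mu_m(n+1)^m$. Now apply Lemma~\ref{square}.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Some final comments and open questions}\label{sec:final}

Dimension one behaves differently. There are $n^{n-2}$ trees but only $n!$ acyclic tournaments, so the two growth constants are $1$ and $1/e$. Accordingly, the factor $e^{-O(n)}$ in Proposition~\ref{propA} is negligible only when $d\ge2$.

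The proof of Proposition~\ref{propC} applies to forests over any field. Our lower bound uses orthogonal projections, and so is confined to characteristic zero. Is $c_d$ also the growth constant for hypertrees over $\mathbb F_2$?

Linial and Morgenstern consider several other notions of acyclicity. Their lower bound in~(\ref{old}) holds even for the smaller class of collapsible tournaments, and they bound by $n^m$ the size of the larger class of tournaments with no cycle in $0/1$ coefficients. By Theorem~\ref{main}, the first class has at most $((c_d+o(1))n)^m$ members and the second has at least that many. We do not know whether either class has the same growth constant as the acyclic tournaments.

\end{document}
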